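\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hh}{\mathbb H}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\renewcommand{\i}{\mathbf i}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

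\title{Finite--gap asymptotics of intermediate long waves with small dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the intermediate long wave equation in the limit of small dispersion. We prove that the semiclassical soliton ensemble of an analytic bump is locally asymptotic to a finite--gap solution, at every time and at all but countably many points. The spectral curve is the double of a slit half--plane, and it is modulated according to the Whitham equations. This describes the oscillations which appear after the wave breaks.

The proof treats the tau function as the partition function of a discrete Coulomb gas on an arc. It combines a Nekrasov equation for this gas with a uniform variance bound coming from the two--dimensional Toda equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Small dispersion limits}

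A smooth solution of the Burgers equation $u_t+2uu_x=0$ typically breaks in finite time. If a dispersive term with a small parameter $\eps$ is added, the shock is replaced by oscillations of wavelength of order $\eps$ and amplitude of order one. Modulation theory \cite{W}, \cite{GP}, \cite{FFM} predicts that on the scale $\eps$ the solution is close to an exact quasi--periodic wave, whose parameters vary on the scale one.

For the Korteweg--de Vries equation this picture is well understood. Lax and Levermore \cite{LL} replaced the initial datum by a nearby one made of order $\eps^{-1}$ solitons, now called a \emph{semiclassical soliton ensemble}, and found its weak limit from a variational problem. Venakides \cite{V} derived the theta function describing the oscillations under an additional ansatz. Deift, Venakides and Zhou \cite{DVZ} proved this description for analytic data by the steepest descent analysis of a $2\times2$ Riemann--Hilbert problem. For the Benjamin--Ono equation with rational data, the oscillations were obtained in \cite{BGGM} from an explicit solution formula.

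\subsection{Soliton ensembles for intermediate long waves}

The intermediate long wave (ILW) equation interpolates between these two models. For a fixed depth $\delta>0$ it reads
\begin{equation}\label{eq_ILW}
u_t+2uu_x+\eps\,\mathcal T u_{xx}=0,\qquad
\widehat{\mathcal Tf}(\xi)=\i\Bigl(\coth(\delta\eps\xi)-\frac1{\delta\eps\xi}\Bigr)\hat f(\xi).
\end{equation}
It is integrable, but its scattering problem is nonlocal \cite{KAS}, and neither of the above methods applies directly. The survey \cite{S} points out the absence of small dispersion results for it. A Weyl law for the solitons was derived formally in \cite{MM}. Recently Mitchell \cite{Mi} introduced soliton ensembles for \eqref{eq_ILW} and proved that they converge in $L^2$ to the solution of the Burgers equation up to the breaking time. As far as we know, the oscillations which appear afterwards have not been described rigorously. The goal of this article is to do so.

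For $0\le\kappa<\pi/(2\delta)$ set $z_\circ=1/(2\delta)$ and
$$
\zeta(\kappa)=\kappa\cot(2\delta\kappa)+\i\kappa,\qquad v(\kappa)=\delta^{-1}-2\kappa\cot(2\delta\kappa).
$$
The curve $\zeta$ starts at $z_\circ$ and runs in the upper half--plane $\Hh$. Take distinct $\kappa_1,\dots,\kappa_N>0$ and a real function $\theta_0$, and put $z_j=\zeta(\kappa_j)$,
\begin{equation}\label{eq_tau}
\theta_{x,t}(\kappa)=\theta_0(\kappa)-2\kappa\bigl(x-v(\kappa)t\bigr),\qquad
\tau(x,t)=\det\Bigl[\delta_{jk}+\frac{\i\, e^{\theta_{x,t}(\kappa_j)/\eps}}{z_j-\bar z_k}\Bigr]_{j,k=1}^N .
\end{equation}
Then
\begin{equation}\label{eq_u}
u^\eps(x,t)=2\eps\,\Im\,\partial_x\log\tau(x+\i\delta\eps,t)
\end{equation}
is an $N$--soliton solution of \eqref{eq_ILW}, see \cite{Ma}, \cite{KAS}, \cite{Mi}.

We call $u_0:\R\to(0,\infty)$ an \emph{analytic bump} if it is real analytic, $u_0'>0$ on $(-\infty,x_0)$ and $u_0'<0$ on $(x_0,\infty)$ for some $x_0$, and $\int u_0^{1/2-\alpha}dx<\infty$ for some $\alpha\in(0,1/2)$. To attach solitons to $u_0$, let
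$$
Z(z)=z-z_\circ-z_\circ\log(z/z_\circ),\qquad \ell(\kappa)=-Z(\zeta(\kappa)).
$$
The function $\ell$ is real, increases from $0$ to $\infty$, and $\ell(\kappa)=\delta\kappa^2+O(\kappa^4)$. For $a\ge0$ let $L(a)$ be the distance between the two positive solutions of $Z(p)=a$. Define $\kappa_*$ by $\ell(\kappa_*)=u_*:=u_0(x_0)$, and for $0\le\kappa\le\kappa_*$ set
\begin{align}
\N(\kappa)&=\frac1{2\pi}\int_\R L\bigl((u_0(y)-\ell(\kappa))_+\bigr)\,dy,\label{eq_Weyl}\\
\theta_0(\kappa)&=2\kappa x_0+2\int_{x_0}^\infty\Bigl[\kappa-\ell^{-1}\bigl((\ell(\kappa)-u_0(y))_+\bigr)\Bigr]dy.\label{eq_phase}
\end{align}
The \emph{soliton ensemble} of $u_0$ is the solution \eqref{eq_u} with
\begin{equation}\label{eq_nodes}
N=\lfloor\N(0)/\eps\rfloor,\qquad \N(\kappa_j)=\eps(j-1/2).
\end{equation}
Formulas \eqref{eq_Weyl}, \eqref{eq_phase} are the WKB Weyl law and phase, cf.\ \cite{MM}, \cite{Mi}. We use them only as a definition. Theorem \ref{Theorem_modulation} shows that they reproduce $u_0$ at $t=0$.

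\subsection{Finite--gap asymptotics}

Let $\Gamma=\zeta([0,\kappa_*])$. We identify functions of $\kappa$ with functions on $\Gamma$, and let $\sigma$ be the measure $-d\N$ on $\Gamma$. Write
$$
G(z,w)=\log\Bigl|\frac{z-\bar w}{z-w}\Bigr|^2,\qquad G\mu(z)=\int G(z,w)\,\mu(dw).
$$
For $\theta=\theta_{x,t}$, the \emph{equilibrium measure} $\mu=\mu_{x,t}$ is the unique maximizer of the strictly concave functional
\begin{equation}\label{eq_energy}
\mathcal E[\mu]=\int\theta\,d\mu-\frac12\int G\mu\,d\mu,\qquad 0\le\mu\le\sigma .
\end{equation}
Set $V=\theta-G\mu$ on $\Gamma$, $\rho=d\mu/d\sigma$ and $E=\{V=0\}$. The measure $\mu$ is characterized by
\begin{equation}\label{eq_EL}
\rho=0\ \text{ on }\{V<0\},\qquad \rho=1\ \text{ on }\{V>0\}.
\end{equation}

\begin{definition}\label{Def_regular}
The equilibrium measure, and the point $(x,t)$, are \emph{regular} if $E$ is a union of finitely many disjoint closed arcs $E_0\ni z_\circ,E_1,\dots,E_g$ of positive length, and $\rho$ is locally bounded away from $0$ and $1$ on $E\setminus F$ for a finite set $F\subset E$. We include the endpoints of the arcs in $F$.
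\end{definition}

For a regular point let $\Omega=\Hh\setminus E$. Let $f^E$ be the bounded harmonic function in $\Omega$ equal to $f$ on $E$ and to $0$ on $\R$. Define
$$
h_1=(2\kappa)^E,\qquad h_2=(2\kappa v)^E,\qquad \omega_j=(\mathbf 1_{E_j})^E,\qquad \D(h,h')=\frac1{4\pi}\int_\Omega\nabla h\cdot\nabla h',
$$
and, for $1\le j,k\le g$,
$$
C_{jk}=\D(\omega_j,\omega_k),\quad \mathbf k_j=\D(h_1,\omega_j),\quad \mathbf w_j=\D(h_2,\omega_j),\quad
\Theta(a)=\sum_{n\in\Z^g}e^{-2\pi^2n\cdot Cn+2\pi\i\, n\cdot a}.
$$
This is the Riemann theta function of the Schottky double of $\Omega$, a surface of genus $g$. For $\nu\in\R^g$ put
\begin{equation}\label{eq_finite_gap}
u_E(X,T;\nu)=2\delta\,\D(h_1,h_1)+2\,\Im\,\partial_X\log\Theta\bigl(\nu+\mathbf k(X+\i\delta)-\mathbf wT\bigr).
\end{equation}
These are finite--gap waves. We refer to \cite{Kr} for the algebro--geometric construction of such solutions and their averaging. If $g=0$, then $u_E$ is a constant.

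\begin{theorem}\label{Theorem_main}
Let $u^\eps$ be the soliton ensemble of an analytic bump.
\begin{enumerate}
\item For every $t\in\R$, the point $(x,t)$ is regular for all but countably many $x$.
\item Let $(x,t)$ be regular and let $(x_\eps,t_\eps)\to(x,t)$ as $\eps\to0$. Then there are phases $\nu_\eps\in\R^g$ such that
$$
u^\eps(x_\eps+\eps X,\,t_\eps+\eps T)-u_E(X,T;\nu_\eps)\to0
$$
uniformly for $(X,T)$ in compact sets, together with all derivatives.
\end{enumerate}
\end{theorem}

The next statement describes the dependence of the wave on the slow variables.

\begin{theorem}\label{Theorem_modulation}
In the same setting:
\begin{enumerate}
\item For $w\in\Hh\setminus\Gamma$, the function $(x,t)\mapsto G\mu_{x,t}(w)$ is Lipschitz. At every regular point,
$$
\partial_xG\mu_{x,t}(w)=-h_1(w),\qquad \partial_tG\mu_{x,t}(w)=h_2(w).
$$
\item Suppose that $y\mapsto y+2tu_0(y)$ is strictly increasing, and define the Burgers solution by $u(y+2tu_0(y),t)=u_0(y)$. Then $(x,t)$ is regular with $g=0$ for all $x$, and $u^\eps(\cdot,t)\to u(\cdot,t)$ locally uniformly.
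\end{enumerate}
\end{theorem}

The compatibility condition $\partial_th_1+\partial_xh_2=0$ in the first part is the Whitham system in the conservation form of \cite{FFM}, \cite{Kr}. The second part gives pointwise convergence in the regime where \cite{Mi} gives convergence in $L^2$.

\begin{remark}
Positive genus does occur. Fix $\kappa\in(0,\kappa_*)$ and $y\in\R$, and let $x=y+v(\kappa)t$. Since $v$ is increasing and $0\le G\mu\le G\sigma$, for large $t$ we have $V(\kappa/2)<0<V(\kappa_*)$. Hence $g\ge1$ whenever such a point is regular.
\end{remark}

\begin{remark}
We determine the spectral curve, the mean, the wave numbers and the frequencies. We do not compute the phases $\nu_\eps$, and we obtain no rate of convergence. As in \cite{LL} and \cite{Mi}, the results concern the soliton ensemble rather than the solution with initial datum exactly $u_0$.
\end{remark}

\subsection{Discrete Coulomb gases}

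Expanding \eqref{eq_tau} in principal minors turns $\tau$ into the partition function of a gas on the points $z_j$, cf.\ \cite{LL}, \cite{LS}. A shift of $(x,t)$ by $O(\eps)$ tilts this gas by a linear statistic, so Theorem \ref{Theorem_main} is a statement about its global fluctuations. For log--gases with several bands, such fluctuations are sums of a Gaussian and a discrete Gaussian, see \cite{BDE}, \cite{Sh} for the continuous case and \cite{BoGG} for the discrete one. The discrete results rest on the equations of Nekrasov \cite{N}, in the form given by Borodin, Gorin and Guionnet \cite{BGG}.

Those theorems do not cover our gas. Its number of particles is free, its interaction is the Green function on a curved arc, and this arc meets the real line at a point where the data may be singular. We adapt the Nekrasov equation of \cite{BGG} and use it only locally, inside the bands. The remaining information comes from one exact identity, Proposition \ref{Prop_Toda}. It bounds variances uniformly in the weights, which makes any analysis of the band edges unnecessary. In the limit it also forces the periodicity which produces the theta function.

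\subsection{Organization of the paper}

Section \ref{Section_setup} defines the gas and lists our assumptions. The variance bound is proved in Section \ref{Section_variance}, the law of large numbers in Section \ref{Section_LLN}, and the Nekrasov equation in Section \ref{Section_Nekrasov}. Section \ref{Section_CLT} contains the central limit theorem. In Section \ref{Section_ILW} we check the assumptions for soliton ensembles and prove Theorems \ref{Theorem_main} and \ref{Theorem_modulation}.

\section{General setup}\label{Section_setup}

\subsection{Definition of the system}

Given distinct \emph{nodes} $z_1,\dots,z_N\in\Hh$ and weights $\mathsf w_j>0$, a \emph{gas} is a random subset $S\subset\{1,\dots,N\}$ with law
\begin{equation}\label{eq_gas}
\mathbb P(S)\propto\prod_{j\in S}\mathsf w_j\prod_{i<j;\ i,j\in S}e^{-G(z_i,z_j)} .
\end{equation}
By the Cauchy determinant formula, the right--hand side is the principal minor $\det A_S$ of the positive definite matrix
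$$
A_{jk}=\frac{\i\sqrt{c_jc_k}}{z_j-\bar z_k},\qquad c_j=2\mathsf w_j\Im z_j .
$$
Thus the partition function is $\det(1+A)$, and $S$ is determinantal with kernel $1-(1+A)^{-1}$. We study the random potential
$$
U(w)=-\sum_{j\in S}G(w,z_j)=\log|B(w)|^2,\qquad B(w)=\prod_{j\in S}\frac{w-z_j}{w-\bar z_j}.
$$
For a finite signed measure $\varphi$ we write $U(\varphi)=\int U\,d\varphi$, and $\varphi(h)=\int h\,d\varphi$ for deterministic $h$. The symbols $\E_\varphi$, $\Var_\varphi$ refer to the law tilted by $e^{U(\varphi)}$. This law is again a gas, with weights $\mathsf w_je^{-G\varphi(z_j)}$. Conditioning on the states of some nodes also gives a gas on the other nodes. For a vector or complex variable $Y$, we write $\Var Y=\E|Y-\E Y|^2$.

\subsection{List of regularity assumptions}

We now let the gas depend on $\eps$, and write $U_\eps$ for its potential.

\begin{assumption}\label{A_nodes}
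The nodes are $z_j=\zeta(\kappa_j)$, with $\kappa_j$ given by \eqref{eq_nodes}. The function $\N$ is H\"older continuous on $[0,\kappa_*]$ with an exponent $\alpha>0$, is analytic with $\N'<0$ on $(0,\kappa_*)$, and $\N(\kappa_*)=0$.
\end{assumption}

\begin{assumption}\label{A_weights}
The weights are $\mathsf w_j=\exp(\theta_\eps(\kappa_j)/\eps)$. There is a continuous function $\theta$ on $[0,\kappa_*]$ with $\theta(0)=0$ such that $\max_j|\theta_\eps(\kappa_j)-\theta(\kappa_j)|\to0$. The functions $\theta_\eps$ are real on $(0,\kappa_*)$, holomorphic in a fixed complex neighborhood of this open interval, and converge there to $\theta$ locally uniformly.
\end{assumption}

Since $\sigma$ gives mass $O(r^\alpha)$ to discs of radius $r$, the potentials of all measures below $\sigma$ are continuous. We define $\mu,V,\rho,E$ from $\theta$ as in the introduction.

\begin{assumption}\label{A_regular}
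The equilibrium measure is regular in the sense of Definition \ref{Def_regular}.
\end{assumption}

These assumptions are preserved by a tilt with a fixed $\varphi$ supported away from $\Gamma$, and $\theta$ does not change.

\section{A uniform variance bound}\label{Section_variance}

The equality in the next statement is the two--dimensional Toda equation \cite{UT} for a soliton tau function. We include a direct proof.

\begin{proposition}\label{Prop_Toda}
For every gas and every $w\in\Hh$ which is not a node,
\begin{equation}\label{eq_Toda}
\E e^{U(w)}\;\E e^{-U(w)}=1+(\Im w)^2\,\Var\nabla U(w)\le\max_je^{G(w,z_j)} .
\end{equation}
\end{proposition}

\begin{proof}
Let $b$ be the diagonal matrix with entries $b_j=(z_j-w)/(z_j-\bar w)$, so that $|b_j|^2=e^{-G(w,z_j)}$. Then $A-bAb^*=yy^*$, where $y_j=\sqrt{2c_j\Im w}/(z_j-\bar w)$. Put $\tilde y=b^{-1}y$, $\mathsf M=1+A$ and $\mathsf R=\mathsf M^{-1}$. The rank one determinant formula gives
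$$
\E e^{U(w)}=\frac{\det(1+bAb^*)}{\det \mathsf M}=1-y^*\mathsf Ry,\qquad \E e^{-U(w)}=1+\tilde y^*\mathsf R\tilde y .
$$
Let $f=b^{-1}-b^*$. One checks that $\sum_{j\in S}f_{jj}=-2\i\,\Im w\;\partial_wU(w)$. The variance formula for determinantal processes therefore gives
$$
(\Im w)^2\Var\nabla U(w)=\Tr(f^*f\mathsf R)-\Tr(f^*\mathsf Rf\mathsf R).
$$
From $1-bb^*=\mathsf M-b\mathsf Mb^*-yy^*$ we get $\mathsf Rf\mathsf R=\mathsf Rb^{-1}-b^*\mathsf R-\mathsf R\tilde yy^*\mathsf R$. Using this identity and then its adjoint, we find that the difference of traces is
$$
y^*\mathsf Rf^*\mathsf R\tilde y=\tilde y^*\mathsf R\tilde y-y^*\mathsf Ry-(y^*\mathsf Ry)(\tilde y^*\mathsf R\tilde y).
$$
This proves the equality. For the inequality let $\beta=\min_j|b_j|\le1$. We have $\mathsf M-yy^*=1+bAb^*\le\beta^{-2}b\mathsf Mb^*$. Hence
\[
\frac1{\E e^{U(w)}}=1+y^*(\mathsf M-yy^*)^{-1}y\ge1+\beta^2\tilde y^*\mathsf R\tilde y\ge\beta^2\,\E e^{-U(w)}.\qedhere
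\]
\end{proof}

\begin{corollary}\label{Cor_var}
If $d$ is the distance from $w$ to the nodes, then
\begin{equation}\label{eq_var}
\Var U(w)\le\frac{4\Im w\,(\Im w+d)}{d^2},\qquad \Var\nabla U(w)\le\frac8{\min(d,\Im w)^2}.
\end{equation}
If $\varphi$ is supported in a compact subset of $\overline\Hh$ away from the nodes, then for every random variable $Y$,
\begin{equation}\label{eq_subgauss}
\log\E e^{U(\varphi)-\E U(\varphi)}\le c\|\varphi\|^2,\qquad
|\E_\varphi Y-\E Y|\le c\|\varphi\|\sup_{0\le a\le1}(\Var_{a\varphi}Y)^{1/2}.
\end{equation}
Here $\|\varphi\|$ is the total variation, and $c$ depends only on the compact set and its distance to the nodes.
\end{corollary}

\begin{proof}
We have $e^{G(w,z)}=1+4\Im w\Im z/|w-z|^2$ and $\Im z\le\Im w+|w-z|$. This gives the second bound in \eqref{eq_var}. The numbers $x_\pm=\E e^{\pm(U(w)-\E U(w))}$ are at least $1$, so $2+\Var U(w)\le x_++x_-\le1+x_+x_-$, which gives the first. Both bounds hold for all tilts. Integrating $\frac d{da}\E_{a\varphi}Y=\operatorname{Cov}_{a\varphi}(Y,U(\varphi))$, we get \eqref{eq_subgauss}.
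\end{proof}

\section{Law of Large Numbers}\label{Section_LLN}

The following is the argument of \cite{LL}. Let $\mu_S=\eps\sum_{j\in S}\delta_{z_j}$.

\begin{proposition}\label{Prop_LLN}
Under Assumptions \ref{A_nodes} and \ref{A_weights}, $\mu_S\to\mu$ weakly in probability. Moreover, for every $r>0$ the following holds with probability tending to one: each node at distance at least $r$ from $E$ is occupied if $V>0$ there, and empty if $V<0$ there.
\end{proposition}

\begin{proof}
H\"older continuity gives $|z_i-z_j|\ge c(\eps|i-j|)^{1/\alpha}$. Since $0\le G(z,w)\le \mathrm{const}-2\log|z-w|$ on $\Gamma\times\Gamma$, the nodes $z_j\ne z_i$ with $|z_i-z_j|\le r$ contribute $O(r^\alpha\log\frac1r)$ to $\eps\sum_jG(z_i,z_j)$, uniformly in $i$ and $\eps$. Off the diagonal, $G$ is continuous. Hence, if deterministic configurations satisfy $\mu_{S_\eps}\to\mu'$, then $\mu'\le\sigma$ and
\begin{equation}\label{eq_potential_conv}
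\max_i\Bigl|\eps\sum_{j\in S_\eps\setminus\{i\}}G(z_i,z_j)-G\mu'(z_i)\Bigr|\to0 .
\end{equation}
It follows that $\eps^2$ times the logarithm of the weight \eqref{eq_gas} tends to $\mathcal E[\mu']$. Every $\mu'\le\sigma$ is such a limit, and there are only $e^{O(1/\eps)}$ configurations. By compactness, $\mathbb P(\mu_S\notin\mathcal O)\le e^{-c/\eps^2}$ for every neighborhood $\mathcal O$ of $\mu$ and small $\eps$.

Suppose that $\mu_S$ lies in a small enough $\mathcal O$. By \eqref{eq_potential_conv}, putting a wrongly occupied or wrongly empty node at distance at least $r$ from $E$ into the right state multiplies the weight by at least $e^{c/\eps}$. A union bound over the nodes finishes the proof.
\end{proof}

\section{Nekrasov's equation}\label{Section_Nekrasov}

Parametrize the interior of $\Gamma$ by $z(s)=\zeta(\N^{-1}(s))$, $0<s<\N(0)$. The nodes become $s_j=\eps(j-1/2)$, and $\sigma$ becomes the Lebesgue measure. In this section $\theta_\eps,\theta,V,\rho$ are functions of $s$. Let $D$ be a small disc centered at a point of $(0,\N(0))$, which we shrink when needed. For a function $f$ put $f^*(s)=\overline{f(\bar s)}$, and similarly for two variables. Define
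$$
\Pi(s)=B(z(s)),\qquad \gamma(s,s')=\frac{z(s)-z(s')}{(s-s')(z(s)-z^*(s'))}.
$$
The function $\gamma$ is holomorphic and has no zeros in $D\times D$. A particle at $s_j\in D$ contributes the factor $(s-s_j)\gamma(s,s_j)$ to $\Pi$. The next statement adapts \cite[Theorem 4.1]{BGG} to our interaction, with the same proof by cancellation of residues.

\begin{theorem}\label{Theorem_Nekrasov}
Under Assumptions \ref{A_nodes} and \ref{A_weights}, for small $\eps$ the function
$$
R_\eps(s)=\E\,\frac{\Pi(s-\eps)}{\Pi(s)}+\beta_\eps(s)\,\E\,\frac{\Pi^*(s)}{\Pi^*(s-\eps)},\qquad
\beta_\eps(s)=e^{\frac{\theta_\eps(s)-\theta_\eps(s-\eps)}\eps}\,
\frac{\gamma(s-\eps,s)\,\gamma^*(s-\eps,s-\eps)}{\gamma(s,s)\,\gamma^*(s,s-\eps)},
$$
is holomorphic in $D$.
\end{theorem}

\begin{proof}
The only possible singularities are simple poles at the nodes $s_k$. The first ratio has a pole there when $k\in S$ and $k-1\notin S$. The second has one when $k-1\in S$ and $k\notin S$. Fix a set $S'$ containing neither $k-1$ nor $k$, and let $\Pi_0$ be its function $\Pi$. Adding a node $j$ to $S'$ multiplies the weight by $\mathsf w_j\Pi_0(s_j)\Pi_0^*(s_j)$. So the configurations $S'\cup\{k\}$ and $S'\cup\{k-1\}$ contribute to the residue
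$$
\eps\,\mathbb P(S')\,\Pi_0(s_{k-1})\Pi_0^*(s_k)
\Bigl[-\mathsf w_k\frac{\gamma(s_{k-1},s_k)}{\gamma(s_k,s_k)}
+\beta_\eps(s_k)\,\mathsf w_{k-1}\frac{\gamma^*(s_k,s_{k-1})}{\gamma^*(s_{k-1},s_{k-1})}\Bigr]=0.\qedhere
$$
\end{proof}

Our estimates degenerate on the real axis, and we pass to the limit with the following lemma.

\begin{lemma}\label{Lemma_normal}
Let $f_\eps$ be holomorphic in $D$, with $|f_\eps(s)|\le c|\Im s|^{-c}$. If $f_\eps$ converges at each point of $D\setminus\R$, then it converges locally uniformly in $D$.
\end{lemma}

\begin{proof}
The functions $\log|f_\eps|$ are subharmonic and have a common integrable majorant. Hence they are locally bounded above, and Vitali's theorem applies.
\end{proof}

The two ratios in $R_\eps$ equal $e^{-I}$ and $e^{I^*}$, where
$$
I(s)=\int_{s-\eps}^s\partial_{s'}U_\eps(z(s'))\,ds' .
$$
The integrand is bounded by $\sum_j|s'-s_j|^{-1}+O(\eps^{-1})$, and the intervals $[s_j,s_j+\eps]$ do not overlap. Together with \eqref{eq_var}, this gives for all tilts $\varphi$
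\begin{equation}\label{eq_I}
|I(s)|\le c\log\frac2{|\Im s|},\qquad \Var_\varphi I(s)\le\frac{c\,\eps^2}{|\Im s|^2}.
\end{equation}
By Proposition \ref{Prop_LLN}, $I(s)\to\G(s):=-\partial_sG\mu(z(s))$ in probability for $s\notin\R$. The function $\G$ is the sum of $\int_{D\cap\R}\rho(s')(s-s')^{-1}ds'$ and a function holomorphic in $D$. So $\G-\G^*$ is holomorphic in $D$, the function $V$ is locally absolutely continuous, and $\xi=\frac12(\G+\G^*+\theta')$ satisfies
\begin{equation}\label{eq_xi}
\xi(s\pm\i0)=\tfrac12V'(s)\mp\i\pi\rho(s)\quad\text{for almost every real }s.
\end{equation}

\begin{proposition}\label{Prop_structure}
The function $\cosh\xi$ extends to a real analytic function on $(0,\N(0))$. On an interval where $|\cosh\xi|<1$ we have $V=0$ and $\cos\pi\rho=\cosh\xi$. On an interval where $|\cosh\xi|>1$ the function $V$ is strictly monotone. If $\cosh\xi\equiv1$ or $\cosh\xi\equiv-1$, then $V\equiv0$.
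\end{proposition}

\begin{proof}
By \eqref{eq_I} and Lemma \ref{Lemma_normal}, the limit
$$
\lim_{\eps\to0} R_\eps=e^{-\G}+e^{\theta'+\G^*}=2e^{(\theta'+\G^*-\G)/2}\cosh\xi
$$
is holomorphic in $D$. Hence so is $\cosh\xi$, and it is real on the axis because $\xi^*=\xi$. By \eqref{eq_xi}, almost everywhere
$$
\sinh(V'/2)\sin\pi\rho=0,\qquad \cosh(V'/2)\cos\pi\rho=\cosh\xi .
$$
Where $|\cosh\xi|<1$, this forces $V'=0$ and $0<\rho<1$, so $V=0$ by \eqref{eq_EL}. Where $|\cosh\xi|>1$, the density is constant, so $V$ is analytic, and $V'$ has no zeros. In the last case $V'=0$ almost everywhere, while $V(z_\circ)=0$.
\end{proof}

Analyticity is used to limit the number of bands in a similar way in \cite{DKM}, \cite{Ku}.

\section{Central Limit Theorem}\label{Section_CLT}

Throughout this section Assumptions \ref{A_nodes}--\ref{A_regular} hold. Let $\mathfrak M$ be the space of finite signed measures with compact support in $\overline\Hh\setminus E$. For $\varphi\in\mathfrak M$ put $K\varphi=(G\varphi)^E$. The kernel of $K$ is $G-G_\Omega$, where $G_\Omega$ is the Green function of $\Omega$ with the same singularity as $G$. Since $K\varphi$ is the potential of the balayage of $\varphi$ onto $E$, we have
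\begin{equation}\label{eq_reproducing}
\D(K\varphi,K\psi)=\psi(K\varphi).
\end{equation}
We write $Q(\varphi)=\D(K\varphi,K\varphi)$ and $\omega=(\omega_1,\dots,\omega_g)$.

\begin{theorem}\label{Theorem_CLT}
Every sequence $\eps\to0$ has a subsequence along which, for some $\nu\in\R^g$ and all $\varphi\in\mathfrak M$ supported away from $\Gamma$,
$$
\log\E e^{U_\eps(\varphi)-\E U_\eps(\varphi)}\to\frac12Q(\varphi)+\log\frac{\Theta(\nu+\varphi(\omega))}{\Theta(\nu)}-\varphi(\omega)\cdot\nabla\log\Theta(\nu).
$$
\end{theorem}

The rest of the section is the proof. As in \cite{J}, we recover the Laplace transform from the means under tilted laws.

\subsection{The limit field}\label{Section_field}

Choose $r_\eps\to0$ so slowly that the event of Proposition \ref{Prop_LLN} with $r=r_\eps$ has probability tending to one. Given this event, the nodes within distance $r_\eps$ of $E$ form a gas. Let $U_\eps^\circ$ be its centered potential. After odd reflection, $U^\circ_\eps$ is harmonic outside a shrinking neighborhood of $E\cup\bar E$ and vanishes at infinity. By Corollary \ref{Cor_var}, these fields are tight for locally uniform convergence. Pass to a subsequence along which they converge in law to a centered random harmonic function $U$ in $\Omega$. From now on $U$ denotes this limit.

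By \eqref{eq_subgauss}, all exponential moments converge. Therefore the equality in \eqref{eq_Toda} and the bounds of Corollary \ref{Cor_var} hold for $U$ under every tilt $\varphi\in\mathfrak M$, with $d=\dist(w,E)$.

If $\varphi$ is supported away from $\Gamma$, then $U_\eps(\varphi)$ has bounded variance, so conditioning on the above event changes its mean by $o(1)$. Hence $U_\eps(\varphi)-\E U_\eps(\varphi)$ also converges to $U(\varphi)$ in law, with all exponential moments. It remains to compute
$$
\Lambda(\varphi)=\log\E e^{U(\varphi)},\qquad\varphi\in\mathfrak M.
$$
The derivative of $\Lambda$ at $\varphi$ in the direction $\psi$ is $\psi(m_\varphi)$, where $m_\varphi(w)=\E_\varphi U(w)$. This function is harmonic in $\Omega$, vanishes on $\R\setminus\{z_\circ\}$ and at infinity, and by Corollary \ref{Cor_var}
\begin{equation}\label{eq_grad}
|\nabla m_\varphi(w)|\le\frac{c_\varphi}{\dist(w,E\cup\R)} .
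\end{equation}

\subsection{The linearized equation}

Let $J_1,\dots,J_q$ be the open arcs which make up $E\setminus F$. Put $\chi_l=(\mathbf 1_{J_l})^E$ and $\chi=(\chi_1,\dots,\chi_q)$.

\begin{proposition}\label{Prop_linear}
Let $\varphi$ be supported away from $\Gamma$. Then $m_\varphi-G\varphi$ extends continuously to each $J_l$, with the same values from both sides, and is constant on $J_l$.
\end{proposition}

\begin{proof}
Work in a disc $D$ around a point of $J_l$. Let $f(s)$ be the holomorphic extension of $-G\varphi(z(s))$ from the real axis, and let $\mathsf m(s)=\partial_sm_\varphi(z(s))$. Let $R_{\eps,\varphi}$ be the function of Theorem \ref{Theorem_Nekrasov} for the tilted gas. In it, $\beta_\eps(s)$ is multiplied by $e^{f(s)-f(s-\eps)}$.

By \eqref{eq_I}, the variances of $e^{-I}$ and $e^{I^*}$ are at most $c\eps^2|\Im s|^{-c}$ under all tilts. So \eqref{eq_subgauss} gives $|R_{\eps,\varphi}-R_\eps|\le c\eps|\Im s|^{-c}$. For a fixed $s\notin\R$, the variable $I-\E I$ is $O(\eps)$ in $L^2$ under both laws. Hence
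$$
\E_\varphi e^{-I}-\E e^{-I}=-e^{-\E I}(\E_\varphi I-\E I)+O(\eps^2)=-\eps\, e^{-\G}\mathsf m+o(\eps),
$$
and similarly for $e^{I^*}$. By Lemma \ref{Lemma_normal}, the limit
$$
\lim_{\eps\to0}\frac{R_{\eps,\varphi}-R_\eps}\eps=-e^{-\G}\mathsf m+e^{\theta'+\G^*}(\mathsf m^*+f')
$$
is holomorphic in $D$. Dividing by $e^{(\theta'+\G^*-\G)/2}$, we see that so is
\begin{equation}\label{eq_linearized}
(\mathsf m+\mathsf m^*+f')\sinh\xi+(\mathsf m^*-\mathsf m+f')\cosh\xi .
\end{equation}

The function $U_\eps(z(s))-U_\eps(z(\bar s))=\log|\Pi/\Pi^*|^2$ is harmonic in $D$ and vanishes on the axis. Apply Lemma \ref{Lemma_normal} to the $\partial_s$--derivative of the difference of its means under $\E_\varphi$ and $\E$, which is $O(1/|\Im s|)$ by Corollary \ref{Cor_var}. We find that $\mathsf m-\mathsf m^*$ is holomorphic in $D$, and that
\begin{equation}\label{eq_odd}
m_\varphi(z(s))-m_\varphi(z(\bar s))\quad\text{is harmonic in $D$ and vanishes on the axis.}
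\end{equation}
Thus the first term of \eqref{eq_linearized} is holomorphic in $D$.

On $J_l$ we have $V=0$, so $\cosh\xi=\cos\pi\rho\in(-1,1)$ by Assumption \ref{A_regular}. By \eqref{eq_xi}, $\sinh\xi=\mp\i\sqrt{1-\cosh^2\xi}$ for $\pm\Im s>0$. It follows that $\mathsf n=\mathsf m+\mathsf m^*+f'$ extends analytically to the axis from each side, with $\mathsf n_-=-\mathsf n_+$. Since $\mathsf n^*=\mathsf n$, we also have $\mathsf n_-=\overline{\mathsf n_+}$. Hence $\Re \mathsf n_\pm=0$. But $\mathsf n$ is the $\partial_s$--derivative of $m_\varphi(z(s))+m_\varphi(z(\bar s))+2\Re f(s)$, so this function is constant along the axis. Together with \eqref{eq_odd}, this proves the claim.
\end{proof}

\begin{corollary}\label{Cor_Phi}
There is a smooth function $\Phi$ on $\R^q$ such that
\begin{equation}\label{eq_Phi}
\Lambda(\varphi)=\tfrac12Q(\varphi)+\Phi(\varphi(\chi)),\qquad\varphi\in\mathfrak M.
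\end{equation}
\end{corollary}

\begin{proof}
Let $\varphi$ be supported away from $\Gamma$. By Proposition \ref{Prop_linear}, for a suitable $\mathbf v\in\R^q$ the harmonic function $W=m_\varphi-K\varphi-\mathbf v\cdot\chi$ vanishes on $\partial\Omega\setminus F$ and at infinity. We claim that $W=0$.

The function $\zeta(\kappa)$ is conformal near each point of $[0,\kappa_*]$, and near $0$ it maps the imaginary axis to $\R$. In the coordinate $\kappa$, the domain $\Omega$ near a point of $F$ is therefore a union of one or two sectors, of angle $\vartheta\in\{\pi/2,\pi,2\pi\}$. In each sector $W$ vanishes on both sides, so its $n$th sine coefficient on the arc of radius $r$ has the form $c_nr^{n\pi/\vartheta}+c_n'r^{-n\pi/\vartheta}$. Integrating \eqref{eq_grad}, we bound $|W|$ by a constant times the logarithm of the inverse distance to the coordinate axes. So the average of $|W|$ over the arc is $O(\log\frac1r)$, and all $c_n'$ vanish. Thus $W$ is bounded, and $W=0$ by the maximum principle.

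Consequently, the derivative of $\Lambda-\frac12Q$ vanishes in every direction $\psi$ with $\psi(\chi)=0$. The map $\varphi\mapsto\varphi(\chi)$ is onto $\R^q$, since the $\chi_l$ are linearly independent. This gives \eqref{eq_Phi} for $\varphi$ supported away from $\Gamma$. Any $\varphi\in\mathfrak M$ is a weak limit of such measures with bounded variation and supports in a fixed compact subset of $\overline\Hh\setminus E$. All terms of \eqref{eq_Phi} pass to this limit.
\end{proof}

\subsection{Periodicity}

\begin{proposition}\label{Prop_periodic}
The function $\Phi$ is the sum of a linear function and a $\Z^q$--periodic one.
\end{proposition}

\begin{proof}
Fix $a\in\R^q$ and $\varphi$ with $\varphi(\chi)=a$. By \eqref{eq_Phi}, the equality in \eqref{eq_Toda} under the tilt $\varphi$ reads
\begin{multline}\label{eq_Toda_limit}
\exp\bigl[K(w,w)+\Phi(a+\chi(w))+\Phi(a-\chi(w))-2\Phi(a)\bigr]\\
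=1+(\Im w)^2\Bigl[4\,\partial_w\partial_{\bar w'}K(w,w')\big|_{w'=w}+\sum_{l,l'}\partial_l\partial_{l'}\Phi(a)\,\nabla\chi_l(w)\cdot\nabla\chi_{l'}(w)\Bigr].
\end{multline}
Let $w=z(s)$ approach a point of $J_l$, with $y=\Im s\downarrow0$. The functions $\chi_{l'}$ extend harmonically across $J_l$ by reflection. Reflection also shows that
$$
G_\Omega(z(s),z(s'))=\log\Bigl|\frac{s-\bar s'}{s-s'}\Bigr|^2+r(s,s'),
$$
where $r$ is smooth and odd in each of $\Im s$, $\Im s'$. In particular, $r(s,s)=O(y^2)$. Since $K=G-G_\Omega$, we obtain
$$
e^{K(w,w)}=\frac{(\Im w)^2}{|z'(s)|^2y^2}\bigl(1+O(y^2)\bigr),\qquad
4\,\partial_w\partial_{\bar w'}K\big|_{w'=w}=\frac1{|z'(s)|^2y^2}+O(1).
$$
Therefore \eqref{eq_Toda_limit} gives
$$
\Phi(a+\chi(w))+\Phi(a-\chi(w))-2\Phi(a)=O(y^2).
$$
Now $\chi(w)=e_l+y\,\partial_y\chi+O(y^2)$, where $e_l$ is the $l$th basis vector. Comparing the terms of order $1$ and $y$, we get
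$$
\Phi(a+e_l)+\Phi(a-e_l)=2\Phi(a),\qquad \mathbf v\cdot\partial_y\chi=0\ \text{ on this side of }J_l,
$$
where $\mathbf v=\nabla\Phi(a+e_l)-\nabla\Phi(a-e_l)$. The harmonic function $\mathbf v\cdot\chi$ is thus constant on $J_l$ and has zero normal derivative there. So it is constant in the connected domain $\Omega$. It vanishes on $\R$, and hence $\mathbf v=0$. Differentiating the first relation, we conclude that $\nabla\Phi(a+e_l)=\nabla\Phi(a)$ for all $a$ and $l$.
\end{proof}

The next step removes the dependence on the auxiliary set $F$.

\begin{proposition}\label{Prop_Psi}
There is a $\Z^g$--periodic function $\Psi$ on $\R^g$ such that $\Lambda(\varphi)-\frac12Q(\varphi)-\Psi(\varphi(\omega))$ is linear in $\varphi$.
\end{proposition}

\begin{proof}
A jump in the boundary values makes the Dirichlet integral infinite. So if $\mathbf v\cdot\chi$ has finite energy, then $\mathbf v$ is constant along each $E_k$ and zero along $E_0$, that is, $\mathbf v\cdot\chi$ is a combination of $\omega_1,\dots,\omega_g$. Take $a\in\R^q$ with $\sum_{l:\,J_l\subset E_k}a_l=0$ for $k=1,\dots,g$. Then $a$ is orthogonal to all such $\mathbf v$. It suffices to show that the periodic part of $\Phi$ is constant in the direction $a$.

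Let $\mathcal H$ be the completion of $\{K\varphi\}$ with respect to $\D$. By \eqref{eq_reproducing}, its elements are harmonic functions $h$ in $\Omega$ of finite energy, and $\D(K\varphi,h)=\varphi(h)$. Suppose that $(h,\mathbf v)\in\mathcal H\oplus\R^q$ is orthogonal to all pairs $(K\varphi,\varphi(\chi))$. Then $\mathbf v\cdot\chi=-h$ has finite energy, so $a\cdot\mathbf v=0$. Hence $(0,a)$ lies in the closure of the set of these pairs. In other words, there are $\varphi_n$ with $Q(\varphi_n)\to0$ and $\varphi_n(\chi)\to a$.

Since $\Lambda$ is convex in the direction $\varphi_n$, formula \eqref{eq_Phi} shows in the limit that $\Phi$ is convex in the direction $a$. Its periodic part is then convex and bounded on every line in this direction, and so is constant on it.
\end{proof}

\subsection{Filling numbers}

\begin{proof}[Proof of Theorem \ref{Theorem_CLT}]
If $g=0$, then $\Psi$ is a constant. Otherwise, for $1\le k\le g$ take a smooth function $f_k$ with compact support in $\Hh$, equal to $1$ near $E_k$ and to $0$ near the other arcs. Let $\varphi_k\in\mathfrak M$ have density $\Delta f_k/(4\pi)$. Then $G\varphi_k=-f_k$ and $K\varphi_k=-\omega_k$. By \eqref{eq_reproducing},
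\begin{equation}\label{eq_charges}
\varphi(\omega_k)=\D(K\varphi,\omega_k),\qquad \varphi_j(\omega_k)=-C_{jk}.
\end{equation}
For small $\eps$, the variable $U^\circ_\eps(\varphi_k)$ is the centered number of particles of the conditioned gas near $E_k$. Hence the vector $n=(U(\varphi_k))_{k=1}^g$ takes values in one coset $n_0+\Z^g$. Let $P$ be its law. By Proposition \ref{Prop_Psi},
\begin{equation}\label{eq_filling}
\log\E e^{\lambda\cdot n}=\tfrac12\lambda\cdot C\lambda+\Psi(-C\lambda)+(\text{linear in }\lambda).
\end{equation}
Since $\Psi$ is periodic, replacing $\lambda$ by $\lambda+C^{-1}e_k$ multiplies the Laplace transform by a constant times $e^{\lambda_k}$. Therefore
$$
P(n)\,e^{(C^{-1}n)_k}=c_k\,P(n-e_k),\qquad k=1,\dots,g,
$$
with constants $c_k>0$. These relations force $P(n)\propto\exp\bigl(-\frac12(n-n_1)\cdot C^{-1}(n-n_1)\bigr)$ for some $n_1\in\R^g$. By Poisson summation, $\E e^{\lambda\cdot n}$ is proportional to $e^{\lambda\cdot n_1+\lambda\cdot C\lambda/2}\,\Theta(\nu-C\lambda)$, where $\nu=n_0-n_1$. Comparing with \eqref{eq_filling}, we see that $\Psi(a)-\log\Theta(\nu+a)$ is affine and periodic, and hence constant.

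In both cases, the constant and the linear term of $\Lambda$ are fixed by $\Lambda(0)=0$ and $\E U=0$.
\end{proof}

\section{Soliton ensembles}\label{Section_ILW}

\subsection{Checking the assumptions}

Let $u_0$ be an analytic bump and let $(x_\eps,t_\eps)\to(x,t)$. Then $\tau(x_\eps,t_\eps)$ is the partition function of the gas with $\theta_\eps=\theta_{x_\eps,t_\eps}-\eps\log(2\kappa)$.

\begin{lemma}
This gas satisfies Assumptions \ref{A_nodes} and \ref{A_weights} with $\theta=\theta_{x,t}$.
\end{lemma}

\begin{proof}
Both $L(a)/\sqrt a$ and $\ell^{-1}(a)/\sqrt a$ are analytic on $[0,\infty)$, and $L'>0$. In particular, $L$ and $\ell^{-1}$ are $\frac12$--H\"older on bounded sets. When $\kappa$ is replaced by $\kappa'$, the integrand of \eqref{eq_Weyl} changes by at most
$$
c\min(u_0,|\kappa-\kappa'|)^{1/2}\le c|\kappa-\kappa'|^\alpha u_0^{1/2-\alpha}.
$$
So $\N$ is H\"older continuous. The integrand of \eqref{eq_phase} is $O(u_0^{1/2})$, so $\theta_0$ is continuous, and $\theta_0(0)=0$.

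For $\kappa\in(0,\kappa_*)$ the roots of $u_0(y)=\ell(\kappa)$ are simple. Near a root, take $u_0(y)-\ell(\kappa)$ as the integration variable and rescale its range to $[0,1]$. This shows that the contribution of a neighborhood of the root is analytic in $\kappa$. Away from the roots the integrands are analytic in $\kappa$, and are $O(u_0)$ in the tails. Thus $\N$ and $\theta_0$ are analytic, and $\N'<0$ because $L'>0$. Finally, $\kappa_j\ge c\eps^{1/\alpha}$, so $\max_j\eps|\log\kappa_j|\to0$.
\end{proof}

\subsection{One band}

For $0<a\le u_*$ let $\Gamma_a=\{\zeta(\kappa):\ell(\kappa)\le a\}$. The full curve $\zeta$ cuts $\Hh$ into two parts. The map $Z$ sends them conformally onto $\Hh$ and onto the strip $-\pi z_\circ<\Im Z<0$, and it sends the curve to the negative axis. Both images are invariant under real translations. Hence the equation $Z(p_a(z))=Z(z)+a$ defines a conformal map $p_a:\Hh\setminus\Gamma_a\to\Hh$, and
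\begin{equation}\label{eq_p}
p_a(z)=z+a+\frac{az_\circ}z+O(z^{-2}),\qquad z\to\infty .
\end{equation}
The function $2\Im z-2\Im p_a$ equals $(2\kappa)^{\Gamma_a}$. It is the potential $G\eta_a$ of a positive measure $\eta_a$ on $\Gamma_a$. The two boundary values of $p_a$ at $\zeta(\kappa)$ are the positive solutions of $Z(p)=a-\ell(\kappa)$. Computing the jump of the normal derivative, we find
\begin{equation}\label{eq_eta}
\eta_a\bigl(\zeta([\kappa,\kappa_*])\bigr)=\frac{L((a-\ell(\kappa))_+)}{2\pi},\qquad
G\eta_a(\zeta(\kappa))=2\kappa-2\ell^{-1}\bigl((\ell(\kappa)-a)_+\bigr).
\end{equation}
In particular, $\sigma=\int_\R\eta_{u_0(y)}\,dy$.

\begin{lemma}\label{Lemma_one_band}
Let $t$ and $u$ be as in the second part of Theorem \ref{Theorem_modulation}. Then $\mu_{x,t}=\int_x^\infty\eta_{u(y,t)}\,dy$. The point $(x,t)$ is regular, with $E=\Gamma_{u(x,t)}$ and $F$ the set of its endpoints. Moreover, $u_E=u(x,t)$.
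\end{lemma}

\begin{proof}
Write $\{y:u(y,t)>a\}=(x_-(a,t),x_+(a,t))$. Then $x_\pm(a,t)=x_\pm(a,0)+2at$, and so $\sigma=\int_\R\eta_{u(y,t)}dy$. Let $\mu$ be the measure in the statement. Fix $\kappa$ and put $H(a)=G\eta_a(\zeta(\kappa))$. This function increases strictly from $0$ to $2\kappa$ on $[0,\ell(\kappa)]$, and is constant afterwards.

Differentiating $Z(\zeta)=-\ell$ gives $(\zeta-z_\circ)\zeta'=-\zeta\ell'$. Since $\Im(\zeta-z_\circ)^2=-\kappa v$, we get $(\kappa v)'=2\kappa\ell'$. Therefore
$$
\int2a\,dH(a)=4\int_0^\kappa\bigl(\ell(\kappa)-\ell(\kappa')\bigr)d\kappa'=2\kappa v(\kappa).
$$
By Fubini's theorem, with $x_\pm=x_\pm(a,t)$,
$$
\theta_{x,t}(\kappa)=\int(x_+-x)\,dH(a),\qquad G\mu(\zeta(\kappa))=\int\bigl[(x_+-x)_+-(x_--x)_+\bigr]dH(a).
$$
Hence
$$
V(\kappa)=\int\bigl[(x_--x)_+-(x-x_+)_+\bigr]dH(a).
$$
This vanishes exactly when $\ell(\kappa)\le u(x,t)$. For larger $\kappa$ it is negative if $x$ lies to the right of the maximum of $u(\cdot,t)$, and then $\mu=0$ there. It is positive if $x$ lies to the left, and then $\mu=\sigma$ there. So \eqref{eq_EL} holds. By \eqref{eq_eta}, both $\mu$ and $\sigma-\mu$ have densities locally bounded below in the interior of $\Gamma_{u(x,t)}$. This proves regularity.

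Finally, let $a=u(x,t)$, so that $h_1=G\eta_a$. Comparing the expansions of $G\eta_a$ and of $2\Im z-2\Im p_a$ at infinity, we get $\int\Im z\,d\eta_a=az_\circ/2$. Thus $2\delta\,\D(h_1,h_1)=4\delta\int\Im z\,d\eta_a=a$.
\end{proof}

\subsection{Regular points}

\begin{lemma}\label{Lemma_comparison}
There is a constant $c_0$ with the following property. Let $\tilde x-x\ge c_0|\tilde t-t|$, and let $\mu,V$ and $\tilde\mu,\tilde V$ correspond to $(x,t)$ and $(\tilde x,\tilde t)$. Then $V\ge\tilde V$, and $\mu\ge\tilde\mu$ on every open arc where $V=\tilde V$. If $\tilde t=t$, then the function
$$
W_0=2(\tilde x-x)\Im z-G(\mu-\tilde\mu),
$$
which equals $V-\tilde V$ on $\Gamma$, satisfies $W_0\ge2(\tilde x-x)\Im p_{u_*}$ in $\Hh$.
\end{lemma}

\begin{proof}
Write $p=p_{u_*}$. By \eqref{eq_p}, there is a real quadratic polynomial $\mathsf P$ with $\mathsf P(p(z))-(z-z_\circ)^2=O(1/z)$. Twice the imaginary part of this difference vanishes on $\R$ and equals $2\kappa v$ on $\Gamma$. It is the potential of a signed measure $\eta'$ on $\Gamma$. Comparing normal derivatives on the two sides of $\Gamma$, we get $|\eta'|\le c_0\eta_{u_*}$, where $c_0$ is the maximum of $|\mathsf P'|$ on the image of the slit. Thus
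$$
\theta_{x,t}-\theta_{\tilde x,\tilde t}=G\eta\ \text{ on }\Gamma,\qquad \eta=(\tilde x-x)\eta_{u_*}+(t-\tilde t)\eta'\ge0 .
$$
The continuous function $W=G(\eta-\mu+\tilde\mu)$ equals $V-\tilde V$ on $\Gamma$. At a point of $\Gamma$ where $W<0$, either $V<0$ or $\tilde V>0$. So $\mu\le\tilde\mu$ on $\{W<0\}$ by \eqref{eq_EL}, and $W$ is superharmonic on this open set. It vanishes on the boundary of the set and at infinity. Hence the set is empty, and $W\ge0$.

Near an open arc on which $W=0$, the function $W$ satisfies the sub--mean value inequality. So it is subharmonic there, which means $\mu-\tilde\mu\ge\eta\ge0$. The last claim follows from $W_0=W+2(\tilde x-x)\Im p$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{Theorem_main}]
Fix $t$ and write $V_x$ for the function $V$ at $(x,t)$.

\emph{The base of $\Gamma$.} Compare $(x,t)$ with the points $(x\pm c_0|t|,0)$, using Lemmas \ref{Lemma_one_band} and \ref{Lemma_comparison}. For $a=\min_\pm u_0(x\pm c_0|t|)>0$, we find that $V_x=0$ on $\Gamma_a$ and that $\rho$ is locally bounded away from $0$ and $1$ in the interior of $\Gamma_a$.

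\emph{The tip $z_*=\zeta(\kappa_*)$.} Let $x<\tilde x$ and suppose that $W_0(z_*)=0$. We have $\Delta W_0\le4\pi\sigma$. The $\sigma$--mass of the disc of radius $r$ around $z_*$ is at most $\N(\kappa_*-r)$, which is $o(r^{1/2})$ by \eqref{eq_Weyl}. So the mean of $W_0$ over the circle of radius $r$ is $o(r^{1/2})$. But the mean of $\Im p_{u_*}$ is at least $cr^{1/2}$, since $p_{u_*}$ has a square root singularity at the tip. This contradicts Lemma \ref{Lemma_comparison}. Hence $V_x(z_*)$ is strictly decreasing in $x$, and vanishes for at most one $x$. We discard this value.

\emph{The interior.} Now $V_x\not\equiv0$. By Proposition \ref{Prop_structure}, the set where $\cosh\xi=\pm1$ is discrete in the interior of $\Gamma$. Between consecutive points of this set, either $V_x=0$ and $\rho$ is continuous with values in $(0,1)$, or $V_x$ has at most one zero. Together with the two previous steps, this shows that $(x,t)$ is regular unless $E$ has an isolated point $z(s_1)$ in the interior of $\Gamma$.

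\emph{Isolated points.} The function $V_x$ cannot change sign at $s_1$. Indeed, if $V_x>0$ on the left and $V_x<0$ on the right, then $\rho$ jumps from $1$ to $0$. This gives $V_x'(s)\to+\infty$ as $s\downarrow s_1$, which is incompatible with $V_x<0$ on the right. The opposite case is symmetric.

Suppose that $V_x<0$ on $\mathcal I\setminus\{s_1\}$, where $\mathcal I$ is a closed interval with rational endpoints and with $s_1$ in its interior. For $\tilde x>x$ we have $V_{\tilde x}\le V_x$, so both equilibrium measures vanish on $\mathcal I$. Then $W_0$ is harmonic near $z(s_1)$, nonnegative, and not identically zero. So it is positive there, and $V_{\tilde x}<0$ on all of $\mathcal I$. Thus $x$ is the largest number for which $\max_{\mathcal I}V_x\ge0$, and it is determined by $\mathcal I$. The case $V_x>0$ on $\mathcal I\setminus\{s_1\}$ is the same, with the roles of $x$ and $\tilde x$ exchanged. Hence only countably many $x$ have isolated points.
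\end{proof}

\subsection{Asymptotics of the solution}

For $|z|<r$ we have the expansion
$$
G(re^{\i\vartheta},z)=\sum_{n\ge1}\frac4n\,r^{-n}\sin(n\vartheta)\,\Im z^n .
$$
So there is a measure $\varphi_{X,T}$ on a fixed large semicircle, linear in $(X,T)\in\R^2$, such that on $\Gamma$
$$
G\varphi_{X,T}=2\Im\bigl(Xz+T(z-z_\circ)^2\bigr)=2\kappa(X-vT).
$$
By \eqref{eq_tau} and \eqref{eq_charges},
\begin{equation}\label{eq_shift}
\frac{\tau(x_\eps+\eps X,t_\eps+\eps T)}{\tau(x_\eps,t_\eps)}=\E e^{U_\eps(\varphi_{X,T})},\qquad
K\varphi_{X,T}=Xh_1-Th_2,\qquad\varphi_{X,T}(\omega)=\mathbf kX-\mathbf wT .
\end{equation}

\begin{proof}[Proof of the second part of Theorem \ref{Theorem_main}]
Take a subsequence as in Theorem \ref{Theorem_CLT}, and let $\tau_\eps(X,T)$ be the first expression in \eqref{eq_shift} multiplied by $e^{-\E U_\eps(\varphi_{X,T})}$. These functions are entire, and by \eqref{eq_subgauss} they are locally bounded on $\mathbb C^2$. By Theorem \ref{Theorem_CLT} and Vitali's theorem they converge locally uniformly to
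\begin{equation}\label{eq_tau_limit}
\exp\Bigl(\tfrac12\D(Xh_1-Th_2,Xh_1-Th_2)+c_1X+c_2T\Bigr)\,\frac{\Theta(\nu+\mathbf kX-\mathbf wT)}{\Theta(\nu)},
\end{equation}
where $c_1,c_2$ are real and $\D$ is extended bilinearly.

We claim that $\tau_\eps(X+\i Y,T)\ne0$ for real $X,T$ and $0<|Y|<\pi/(2\kappa_*)$. Up to a nonzero factor, it equals $\det(1+\mathsf DA)$, where $A$ is positive definite and $\mathsf D=\operatorname{diag}(e^{-2\i\kappa_jY})$. If $(1+\mathsf DA)y=0$, then
$$
0=\Im(y^*Ay)=-\sum_j\sin(2\kappa_jY)|y_j|^2 .
$$
All the sines have the same sign, so $y=0$. By Hurwitz's theorem, the limit \eqref{eq_tau_limit} has no zeros in this range of $Y$ either.

The range includes $Y=\delta$, because $\kappa_*<\pi/(2\delta)$. Real linear terms in $\log\tau$ do not contribute to \eqref{eq_u}. Therefore
$$
u^\eps(x_\eps+\eps X,t_\eps+\eps T)=2\,\Im\,\partial_X\log\tau_\eps(X+\i\delta,T)\to u_E(X,T;\nu)
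$$
locally uniformly with all derivatives. Every sequence has such a subsequence. So, in a metric for this convergence, the distance from the left--hand side to the set of smooth functions of the form \eqref{eq_finite_gap} tends to zero. We choose $\nu_\eps$ to realize this distance up to $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem_modulation}]
The second part follows from Lemma \ref{Lemma_one_band} and Theorem \ref{Theorem_main}, applied to arbitrary sequences $x_\eps\to x$.

For the first part, let $\mathcal P_\eps(x,t)=-\eps\,\E U_\eps(w)$, where the gas is the one at $(x,t)$. By Proposition \ref{Prop_LLN}, $\mathcal P_\eps(x,t)\to G\mu_{x,t}(w)$. The partial derivatives of $\mathcal P_\eps$ are, up to sign, the covariances of $U_\eps(w)$ with $U_\eps(\varphi_{1,0})$ and $U_\eps(\varphi_{0,1})$. They are uniformly bounded by Corollary \ref{Cor_var}, so the limit is Lipschitz.

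Let $(x,t)$ be regular. By Theorem \ref{Theorem_CLT} and \eqref{eq_shift}, every subsequential limit of the change in $\E U_\eps(w)$ under the tilt $\varphi_{X,T}$ has the form
$$
Xh_1(w)-Th_2(w)+\omega(w)\cdot\bigl[\nabla\log\Theta(\nu+\mathbf kX-\mathbf wT)-\nabla\log\Theta(\nu)\bigr].
$$
The last term is bounded by a constant $c$ independent of $X,T,\nu$. This holds for all sequences $(x_\eps,t_\eps)\to(x,t)$. So for each $X>0$, all $(x',t')$ close enough to $(x,t)$ and all small $\eps$,
$$
\bigl|\mathcal P_\eps(x'+\eps X,t')-\mathcal P_\eps(x',t')+\eps Xh_1(w)\bigr|\le(c+1)\eps .
$$
Sum over consecutive steps and let $\eps\to0$. The difference quotients of $G\mu_{x,t}(w)$ in $x$, for small enough increments, are then within $(c+1)/X$ of $-h_1(w)$. Since $X$ is arbitrary, $\partial_xG\mu_{x,t}(w)=-h_1(w)$. The derivative in $t$ is found in the same way.
\end{proof}

\end{document}
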